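# Fitting Tree Metrics and Ultrametrics with Minimum Disagreements within a Factor Below Two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given distances between all pairs of $n$ points, we seek a tree metric, or an ultrametric, that disagrees with as few of them as possible. The best known approximation factors were 30 for tree metrics and 5 for ultrametrics. We give deterministic polynomial-time $(24/13+\varepsilon)$-approximations for both problems. We also show that any $\rho$-approximation for ultrametrics yields a $(\rho+\varepsilon)$-approximation for tree metrics, improving the factor $6\rho$ of Kipouridis.

## 1. Introduction

An instance is a set $V$ of $n$ points with a function $D:\binom V2\to\mathbb Q_{\ge0}$. In *$L_0$ Fitting Tree Metrics* we seek a tree metric $M$ on $V$ minimizing the number of pairs with $M(u,v)\ne D(u,v)$. In *$L_0$ Fitting Ultrametrics*, also called Ultrametric Violation Distance, $M$ must be an ultrametric. As in [Kip], zero distances and auxiliary tree nodes are allowed.

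**Previous results.** Cohen-Addad, Fan, Lee and de Mesmay [CFLM] gave the first constant factor for ultrametrics. Charikar and Gao [CG] obtained factor 5, and An, Kao, Lee and Lee [AKLL] matched it deterministically. Kipouridis [Kip] proved that a $\rho$-approximation for ultrametrics gives a $6\rho$-approximation for tree metrics, and hence factor 30. These are the best bounds we know of; see also the recent account in [BDMN]. Both problems are APX-hard [CG, Kip].

**New results.**

**Theorem 1.** For every fixed $\varepsilon>0$, both problems have deterministic polynomial-time $(24/13+\varepsilon)$-approximation algorithms. In particular, both can be approximated within $1.847$.

**Theorem 2.** Fix $\rho\ge1$ and $\varepsilon>0$. A polynomial-time $\rho$-approximation for $L_0$ Fitting Ultrametrics yields, as a black box, a polynomial-time $(\rho+\varepsilon)$-approximation for $L_0$ Fitting Tree Metrics. Conversely, a $\rho$-approximation for tree metrics yields a $\rho$-approximation for ultrametrics.

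Thus the two problems have the same approximation threshold. The degrees of our polynomials are very large, and we do not claim that $24/13$ is optimal.

**Approach.** We repeatedly improve a reference solution. If it has $\Omega(n^2)$ errors, an additive approximation suffices (Section 3). If one point carries $\Omega(n)$ errors, we delete it and recurse; a stability lemma (Section 2) lets us reinsert it almost without loss.

Otherwise the optimum is close to the reference in every row (Section 4). For trees, the reference then gives the exact depths of all points in an optimal rooted tree, which leads to Theorem 2 (Section 5). For ultrametrics, it identifies subsets on which we can safely recurse (Section 7). The remaining points are handled by local search (Section 6).

**Credit.** Section 6 builds on the $(24/13+\varepsilon)$-approximation for correlation clustering of Cohen-Addad, Lolck, Pilipczuk, Thorup, Yan and Zhang [CLP+]. Cluster-insertion local search within small candidate sets, reweighting of cut edges, and pivoting on three solutions are their ideas. We extend them to clusters that carry arbitrary ultrametrics. The cores of Section 7 are analogous to the atoms of [CLLN].

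Passing from additive to multiplicative guarantees is a familiar strategy for dense problems [KS]. Discretizing real positions by sampled anchors appears in [CFG+, BDMN]. The transformation from rooted trees to ultrametrics is from [ABFPT], and the clamping step is from [CDKPT, Kip]. Apart from elementary facts about tree metrics and ultrametrics, everything we use is proved below.

## 2. Preliminaries and stability

In ultrametric instances we also allow *blank* entries $D(u,v)=\bot$, which equal no number. A pair is an *error* of $M$ if $M(u,v)\ne D(u,v)$. We write $\operatorname{cost}(M)$ for the number of errors, $\operatorname{opt}$ for the minimum cost, and $\deg_M(v)$ for the number of errors containing $v$. The *row* of $v$ is $M(v,\cdot)$, with $M(v,v)=0$. A pair on which two solutions differ is an error of at least one of them.

Let $\Lambda$ consist of $0$ and the numerical entries of $D$. We use three standard facts.

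* **(U1)** Applying a nonnegative nondecreasing function to the distances between distinct points preserves ultrametricity. In particular, we may round all distances down to $\Lambda$, which creates no new error.
* **(U2)** Ultrametrics bounded by $h$ on disjoint sets, placed at distance $h$ from each other, form an ultrametric.
* **(U3)** If $Y$ is an ultrametric on $P$ and each point $v$ has a *label* $(p_v,t_v)\in P\times\mathbb R_{\ge0}$, then the following is an ultrametric:
$$U(u,v)=\max\{t_u,t_v,Y(p_u,p_v)\}\qquad(u\ne v).\tag{1}$$

By giving each $p\in P$ the label $(p,0)$, we can use (1) to *attach* any number of new points to $Y$ simultaneously. The row of a new point on $P$ depends only on its own label. Every one-point extension of $Y$ arises this way, with $p_v$ a nearest point to $v$.

A cheapest one-point extension of a solution can be found in polynomial time. For ultrametrics, try all labels in $P\times\Lambda$. For trees, the new point $v$ hangs by a pendant edge from some position on an edge of the tree. For a fixed edge, each equation $M(v,w)=D(v,w)$ is linear in the position and the pendant length. It suffices to try the vertices of the resulting line arrangement, including the boundary lines of the feasible region.

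**Lemma 3 (stability).** Let $M,M'$ be two ultrametrics, or two tree metrics, on $P\neq\emptyset$ that differ on $d$ pairs. Suppose $M$ is extended, within its class, to a new point $v$. Then $M'$ has an extension in the same class whose row at $v$ differs from $M(v,\cdot)$ in at most

* $\sqrt{2d}$ entries for ultrametrics, using a label of the form $(p,M(v,p))$;
* $3\sqrt d$ entries for tree metrics.

*Proof for ultrametrics.* Order $P$ as $w_1,\dots,w_m$ by nondecreasing distance from $v$. For $j\ge i$,
$$M(v,w_j)=\max\{M(v,w_i),M(w_i,w_j)\}.$$
Let $d_i$ count the $j>i$ for which $M,M'$ differ on $w_iw_j$. Attaching $v$ to $M'$ with label $(w_i,M(v,w_i))$ changes at most $i-1+d_i$ entries. If the best of these labels changes $e\le m$ entries, then $d\ge\sum_{i=1}^e(e-i+1)\ge e^2/2$.

*Proof for trees.* Let $s=\lfloor\sqrt d\rfloor+1$. If $|P|<2s$, hang $v$ from any $w\in P$ at distance $M(v,w)$. This changes at most $2(s-1)$ entries.

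Otherwise root the tree of $M$ at $v$ and list $P$ in depth-first order. Let $A$ be the first $s$ points, $B$ the last $s$, and $I$ the rest. Suppose $M,M'$ differ on $d_1$ pairs of $A\times B$ and on $d_2$ pairs of $(A\cup B)\times I$. They agree on $s^2-d_1>d_2$ pairs $(a,b)\in A\times B$. Summed over these pairs, the number of differences in $\{a,b\}\times I$ is at most $sd_2$. So we can fix an agreeing pair $(a,b)$ with at most $s-1$ such differences.

Let $x$ be the lowest common ancestor of $a$ and $b$. Every $w\in I\cup\{a,b\}$ is a descendant of $x$, and $x$ lies on the $a$–$b$ path. Therefore
$$M(v,w)=M(v,x)+\max\{M(a,w)-M(a,x),\ M(b,w)-M(b,x)\}.$$
In the tree of $M'$, take the position on the $a$–$b$ path at distance $M(a,x)$ from $a$. Hang $v$ there by an edge of length $M(v,x)$. The new row obeys the same formula, with $M'(a,w),M'(b,w)$ replacing $M(a,w),M(b,w)$. At most $s-1$ entries change in $I$, and at most $2(s-1)$ in $A\cup B$. ∎

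## 3. Additive approximation

The first lemma is standard [AKK, GGR]. We include a proof because we need arbitrary unary costs.

**Lemma 4.** Fix $q$ and $\gamma>0$. Suppose each of $n$ variables has a nonempty list of at most $q$ labels, with arbitrary unary costs and with pair costs in $[0,2]$. A labeling of cost within $\gamma n^2$ of the minimum can be found in deterministic polynomial time.

*Proof.* Split the variables into $b$ batches of size at most $\lceil n/b\rceil$. For the analysis, start with an optimal labeling and modify one batch $B$ at a time.

For each $v\in B$ and each label of $v$, consider the unary cost plus the pair costs to the currently labeled variables outside $B$. Estimate the second term from a common sample of $r$ variables, drawn uniformly and independently; those in $B$ contribute zero. Each estimate is unbiased and has standard deviation at most $n/\sqrt r$. So for some sample, the absolute estimation errors sum to at most $q|B|n/\sqrt r$. Give each $v\in B$ its label of smallest estimate. The cost rises by at most $q|B|n/\sqrt r+|B|(|B|-1)$.

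The total rise is at most $(q/\sqrt r+1/b)n^2\le\gamma n^2$ for suitable constants $r,b$. The final labeling is determined by the $b$ labeled samples, and we try all $(nq)^{rb}$ possibilities. ∎

Fix an integer $r$. A *template* is an ultrametric on $[r]$ with values in $\Lambda$; there are polynomially many. Given $N\subseteq V$ and $v\in N$, let $\Lambda_v$ consist of $0$ and the numbers occurring at least $|N|/r$ times among the entries $D(v,w)$, $w\in N\setminus\{v\}$. Then $|\Lambda_v|\le r+1$.

**Lemma 5.** Let $U$ be an ultrametric on a nonempty set $S\subseteq N$. There are a template $Y$ and labels $(p_v,t_v)\in[r]\times\Lambda_v$, $v\in S$, for which (1) has at most $\operatorname{cost}(U)+2|N|^2/r$ errors on $S$. No $t_v$ and no value of $Y$ exceeds $\max U$.

*Proof.* Round $U$ down to $\Lambda$. Sample $r$ points of $S$ uniformly and independently, and let $Y$ record their distances. Let $p_v$ index a sample point nearest to $v$, and let $t_v$ be its distance from $v$.

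The value (1) is at least $U(u,v)$. Equality holds if some sample point is within $U(u,v)$ of $u$, since then $u$, $v$ and their nearest sample points lie in a ball of diameter $U(u,v)$. For fixed $u$, a uniform $v\in S$ is strictly closer to $u$ than all sample points with probability at most $1/(r+1)$. Hence some sample changes at most $|N|^2/r$ distances.

Now replace each $t_v\notin\Lambda_v$ by $0$. A correct pair $uv$ can be spoiled only if $D(u,v)$ equals a replaced value $t_u$ or $t_v$. There are at most $|N|\cdot|N|/r$ such pairs. ∎

**Lemma 6.** For both problems and every fixed $\gamma>0$, a solution of cost at most $\operatorname{opt}+\gamma n^2$ can be found in deterministic polynomial time.

*Proof.* For ultrametrics, apply Lemma 4 to every template and use Lemma 5 with $S=N=V$.

For trees, assume $n\ge3$ and fix a large integer $r\ge4$. Enumerate all trees $\Sigma$ with between $2$ and $2r$ nodes and all sets $R\subseteq V$ of at most $r$ points. Consider a nonnegative parameter vector $\theta$ of constant dimension. It consists of a length $\lambda_e$ for each edge $e$ of $\Sigma$, and a number $\theta_{wx}$ for each $w\in R$ and node $x$ of $\Sigma$.

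A label of $v$ specifies an edge $e=xy$ and, for each end of $e$, either no anchor or an *anchor* in $R\setminus\{v\}$. It defines two numbers $a_x,a_y$ by the following rules, which are symmetric in $x$ and $y$.

* If $x$ has anchor $w$, then $a_x=D(v,w)-\theta_{wx}$.
* If $x$ has an anchor and $y$ does not, then $a_y=a_x+\lambda_e$.
* If neither end has an anchor, then $a_x=a_y=\lambda_e$.

The label is *feasible* if $|a_x-a_y|\le\lambda_e\le a_x+a_y$. In that case we can hang $v$ from $e$ so that its distances to $x,y$ are $a_x,a_y$. Labels without anchors are always feasible.

If $u,v$ have labels on different edges, their resulting distance is an affine function of $\theta$. Give the two labels pair cost $0$ if their edges differ and this distance equals $D(u,v)$, and pair cost $1$ otherwise. A feasible labeling yields a tree metric whose cost is at most that of the labeling.

The coordinate hyperplanes, the feasibility inequalities and the distance equations define $O(n^2)$ hyperplanes in constant dimension. For every vertex $\theta\ge0$ of their arrangement, apply Lemma 4 to the feasible labels with accuracy $1/r$. Output the best tree found. It remains to show that some enumerated choice has a labeling of cost at most $\operatorname{opt}+3n^2/r$.

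Represent an optimum by a plane tree $T$ whose leaves are the points and whose internal nodes have degree three, allowing edges of length zero. Mark every $\lceil n/r\rceil$-th leaf in cyclic order, starting with the first. This marks between $3$ and $r$ leaves. Let $\Sigma$ be the subtree they span, with degree-two nodes suppressed.

Assign each point to the edge of $\Sigma$ from which it hangs; a marked leaf is assigned to its incident edge. An edge receives at most one marked leaf and two runs of consecutive unmarked leaves, one on each side. Thus at most $n^2/r$ pairs share an edge.

For a point $v$ and an end $x$ of its edge $e$, let $G(v,x)$ be the set of points $w$ such that $vw$ is not an error and the edge of $w$ lies in the component of $\Sigma-e$ containing $x$. Choose $R$ by $r$ independent uniform draws. Since $g(1-g/n)^r\le n/r$ for $0\le g\le n$, for some $R$ the sets $G(v,x)$ missed by $R$ have total size at most $2n^2/r$.

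Give $v$ an anchor from $R\cap G(v,x)$ at $x$ whenever one exists. Use the true edge lengths and put $\theta_{wx}=T(w,x)$. Each anchored end then has $a_x=T(v,x)$, so all the labels are feasible. A correct pair on different edges has pair cost $0$ whenever the two ends facing each other are anchored. The labeling therefore costs at most $\operatorname{opt}+3n^2/r$.

Finally, consider all $\theta\ge0$ that keep these labels feasible and keep their zero pair costs zero. They form a nonempty polyhedron containing no line. It has a vertex, and the algorithm enumerates that vertex. ∎

## 4. Reduction to rigid tasks

Fix one of the two problems, a constant $\rho\ge1$, and $0<\delta\le1/10$. Put $\eta=(\delta/100)^2$.

A *task* is an instance together with a reference solution $M_0$, whose cost we denote by $k$. A solution is *good* if its cost is at most
$$\min\{k,\ \rho\operatorname{opt}+\delta k\}.$$
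The first bound can always be enforced by returning $M_0$ when it is cheaper, and we do so throughout.

A polynomial-time algorithm for finding good solutions gives a $\rho/(1-\delta)$-approximation. Start with the all-zero metric, and use each output as the next reference until the cost stops decreasing. This takes $O(n^2)$ rounds, and at the end $k\le\rho\operatorname{opt}+\delta k$.

We find good solutions recursively. A task with one point is trivial. Otherwise let $M^*$ be an optimum and distinguish three cases.

**Case 1: $k\ge\eta n^2$.** Apply Lemma 6 with $\gamma=\delta\eta$.

In the other two cases $k<\eta n^2$. Any two solutions of cost at most $k$ differ on at most $2k$ pairs, and
$$3\sqrt{2k}<\delta n/20.\tag{2}$$

**Case 2: some $v$ has $\deg_{M_0}(v)\ge n/20$.** Recursively find a good solution for the task restricted to $V\setminus\{v\}$, and take its cheapest extension to $v$. By Lemma 3 and (2), some extension has a row differing from $M^*(v,\cdot)$ in at most $\delta\deg_{M_0}(v)$ entries. The total cost is therefore at most
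$$\rho\bigl(\operatorname{opt}-\deg_{M^*}(v)\bigr)+\delta\bigl(k-\deg_{M_0}(v)\bigr)+\deg_{M^*}(v)+\delta\deg_{M_0}(v)\le\rho\operatorname{opt}+\delta k.$$

**Case 3: otherwise.** We call the task *rigid*. Sections 5 and 7 handle this case using the following property.

**Lemma 7.** In a rigid task, every row of $M^*$ differs from the corresponding row of $M_0$ in fewer than $n/8$ entries.

*Proof.* Delete $v$ from $M^*$ and reinsert it by Lemma 3, imitating $M_0(v,\cdot)$. Optimality and (2) give $\deg_{M^*}(v)\le\deg_{M_0}(v)+\delta n/20$. The two rows differ in at most $\deg_{M^*}(v)+\deg_{M_0}(v)<(2+\delta)n/20<n/8$ entries. ∎

## 5. From trees to ultrametrics

**Lemma 8.** A $\rho_0$-approximation for ultrametric instances without blanks gives a $(\rho_0+\delta)$-approximation for instances with blanks.

*Proof.* If there is a blank, then $\operatorname{opt}\ge1$. Replace each point by $q=\lceil n/\delta\rceil$ copies at mutual distance zero. Copies of a nonblank pair inherit its entry. Each copy of a blank pair gets a fresh number, used nowhere else. The new optimum is at most $q^2\operatorname{opt}$.

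Run the given algorithm. An ultrametric on $nq$ points has at most $nq$ distinct values, so the output matches at most $nq$ fresh entries. Restrict it to one uniformly random copy of each point. The expected cost for $D$ is at most
$$(\rho_0q^2\operatorname{opt}+nq)/q^2\le(\rho_0+\delta)\operatorname{opt}.$$
Derandomize by conditional expectations. ∎

Now consider a rigid tree task. Let $o$ be a centroid of the reference tree, that is, a node whose removal leaves at most $n/2$ points in each component. Put $g_v=M_0(o,v)$.

**Lemma 9.** Some tree representing $M^*$ has a node at distance exactly $g_v$ from every point $v$.

*Proof.* Apply Lemma 3 with $o$ as the new point. By (2), we get a tree for $M^*$ with a node $o^*$ whose distances $g_v^*$ equal $g_v$ for all but at most $n/20$ points. Call $v$ *regular* if $g_v^*=g_v$. Contract all edges of length zero in this tree.

For each $u$, at least $n/2$ points $w$ satisfy $M_0(u,w)=g_u+g_w$. By Lemma 7, the set
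$$P_u=\{w\text{ regular}: M^*(u,w)=g_u+g_w\}$$
has size at least $n/2-n/8-n/20>n/8$.

Fix $v$. For $w\in P_v$, the triangle inequality gives $g_v+g_w\le g_v^*+g_w$. Thus $g_v\le g^*_v$, and we are done if $v$ is located at $o^*$.

Otherwise let $A$ be the set of points in the component containing $v$ after $o^*$ is removed. More than $n/8$ regular points lie outside $A$. This is clear if $A$ has no regular point. If $u\in A$ is regular, then every $w\in P_u$ satisfies $M^*(u,w)=g_u^*+g_w^*$, and so lies outside $A$.

By Lemma 7, some regular $w\notin A$ has $M^*(v,w)=M_0(v,w)$. Then $g_v^*+g_w=M_0(v,w)\le g_v+g_w$, so $g_v^*\le g_v$. ∎

**Proof of Theorem 2.** Given a $\rho_0$-approximation for ultrametrics, use Section 4 with $\rho=\rho_0+\delta$. Only rigid tasks remain. Put
$$H=\max_v g_v,\qquad \ell_v=H-g_v,\qquad I_{uv}=[\max\{\ell_u,\ell_v\},H].$$
For a matrix $M$, define $\widehat M(u,v)=\frac12(M(u,v)+\ell_u+\ell_v)$ for $u\ne v$. This transformation preserves agreements and disagreements.

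Root the optimal tree at the node given by Lemma 9. Then $\widehat{M^*}(u,v)$ is $H$ minus the depth of the lowest common ancestor of $u,v$. So $\widehat{M^*}$ is an ultrametric with $\widehat{M^*}(u,v)\in I_{uv}$.

Conversely, every ultrametric $U$ with $U(u,v)\in I_{uv}$ for all pairs equals $\widehat M$ for a tree metric $M$. To see this, draw the dendrogram in which $u,v$ meet at height $U(u,v)$, and move each $v$ up to height $\ell_v$.

Obtain $D'$ from $\widehat D$ by blanking each entry outside its interval $I_{uv}$. The ultrametric $\widehat{M^*}$ has cost $\operatorname{opt}$ for $D'$. Lemma 8 therefore gives an ultrametric $U$ of cost at most $\rho\operatorname{opt}$ for $D'$. Replace $U(u,v)$ by
$$\min\{H,\max\{U(u,v),\ell_u,\ell_v\}\}.$$
This is an ultrametric by (U1) and (U3). It has no new errors, because every nonblank entry lies in its interval. Transforming back gives a tree metric of cost at most $\rho\operatorname{opt}$. Section 4 now yields the ratio $(\rho_0+\delta)/(1-\delta)$, which is at most $\rho_0+\varepsilon$ for small $\delta$.

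Bit lengths stay polynomial. Lemma 6 depends only on the input, and the black-box output can be rounded by (U1). Each of the $O(n^3)$ other steps forms its distances from earlier numbers by a bounded number of additions, subtractions and halvings. It therefore increases their magnitude and common denominator by at most a constant factor.

For the converse, suppose we have a $\rho$-approximation for trees. Given an ultrametric instance, add more than $\rho\binom n2$ new points, at distance $0$ from each other and at distance $\max D$ from the old points. By (U1) and (U2), the tree optimum of the new instance is at most the old ultrametric optimum. In a $\rho$-approximate tree, some new point has no error with any old point. The old points are equidistant from it, so their induced metric is the required ultrametric. ∎

## 6. Ultrametrics with fees

This section solves an auxiliary problem. We are given an instance on a set $L$, a number $h>0$, and integers $a_v\ge b_v\ge0$ written in unary.

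A solution is an ultrametric $F$ bounded by $h$. Its *clusters* are the classes of the relation $F(u,v)<h$. Point $v$ pays the *fee* $b_v$ if its cluster is a singleton, and $a_v$ otherwise. We minimize $f(F)$, which is $\operatorname{cost}(F)$ plus all fees. Let $f_{\min}$ be the minimum.

Call a pair *negative* if $D(u,v)=h$, and *positive* otherwise. Let $E$ be the set of positive pairs. A negative pair inside a cluster is always an error. Let $C(F)$ be the set of positive pairs joining different clusters. Let $i(F)$ be the number of errors inside clusters plus all fees. Then
$$f(F)=|C(F)|+i(F).$$
To *isolate* a point is to put it at distance $h$ from all others. This increases no fee.

**Proposition 10.** For every fixed $\gamma>0$, we can find in deterministic polynomial time a solution with
$$f(F)\le(24/13+\gamma)f_{\min}+\gamma|E|.$$

### 6.1 Local search

**Lemma 11.** For every fixed integer $\kappa\ge1$, we can list in polynomial time subsets of $L$, called *windows*, with the following property. There is a solution $F_*$ with $f(F_*)\le f_{\min}+2|E|/\kappa$ whose nonsingleton clusters $S$ lie in windows $N_S$ satisfying $\sum_S|N_S|^2\le512\kappa^4|E|$.

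*Proof.* Let $\Gamma(v)$ be the closed neighborhood of $v$ in the graph $(L,E)$. Start from an optimum. While some $v$ in a nonsingleton cluster $S$ satisfies
$$|\Gamma(v)\cap S|\le|S|/2\quad\text{or}\quad|\Gamma(v)|>\kappa|S|,$$
isolate $v$. In the first case $f$ does not increase, since $v$ has more negative than positive pairs in $S$. In the second case it increases by at most $|S|\le(|\Gamma(v)|-1)/\kappa$. Each point is isolated at most once, so the resulting solution $F_*$ satisfies the bound on $f$.

For $2\le s\le|L|$, let $L_s=\{v:|\Gamma(v)|\le\kappa s\}$. For all $x,y\in L_s$, put $A=(\Gamma(x)\cup\Gamma(y))\cap L_s$ and list the window
$$N=\{v:|\Gamma(v)\cap A|\ge s/4\}.$$
Since $\sum_{u\in A}|\Gamma(u)|\le2\kappa^2s^2$, we have $|N|\le8\kappa^2s$.

Let $S$ be a cluster of $F_*$ of size $s\ge2$. Then $S\subseteq L_s$. For independent uniform $x,y\in S$, each point of $S$ lies outside $A$ with probability less than $1/4$. Some choice therefore has $|S\setminus A|\le s/4$, and its window contains $S$. Finally, $S$ contains at least $s(s-1)/4\ge s^2/8$ positive pairs, which gives the bound on the sum. ∎

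Fix this $F_*$ for the analysis, and write $C_*=C(F_*)$.

**Lemma 12.** Fix $\xi>0$. Given weights $w:E\to[1,2]$ that are multiples of $1/6$, we can find in polynomial time a solution $F$ with
$$w(C(F))+2i(F)+|C(F)\cap C_*|\le2w(C_*)+2i(F_*)+\xi|E|.$$

*Proof.* Let $\Phi(F)=w(C(F))+2i(F)$. The contribution of a pair to $\Phi$ lies in $[0,2]$ and is determined by its distance. Fix an integer $r\ge2560\kappa^4/\xi$. Start with all points isolated, and consider two kinds of moves from the current solution $F$.

The first kind isolates one point.

For the second kind, choose a window $N$ and a template with values below $h$. Each $v\in N$ either *stays* or takes a label $(p_v,t_v)\in[r]\times\Lambda_v$ with $t_v<h$. The points that do not stay form a new cluster with distances (1), at distance $h$ from all other points. The remaining distances are unchanged.

Evaluate such a choice by the new value of $\Phi$, computed as if every moved point had fee $a_v$ and every other point kept its current fee. This is an upper bound on the true new value. Up to an additive constant, it is a labeling cost on $N$ as in Lemma 4: fees and pairs leaving $N$ give the unary costs. For each window and template, compute one move by Lemma 4 with accuracy $1/r$.

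Apply computed moves as long as one decreases $\Phi$. This takes polynomial time, because $6\Phi$ is a polynomially bounded nonnegative integer. Let $F$ be the final solution.

For a cluster $S$ of $F_*$, let $\Phi_S$ be the part of $\Phi$ contributed by pairs meeting $S$ and by the fees of points in $S$. If $S$ is a singleton, the first kind of move shows $\Phi_S(F)\le\Phi_S(F_*)$.

Otherwise consider moving exactly $S$, with the template and labels that Lemma 5 gives for $F_*|_S$ in the window $N_S$. This choice has value at most $\Phi(F)-\Phi_S(F)+\Phi_S(F_*)+4|N_S|^2/r$. The move computed for this window and template does not improve $F$, so
$$\Phi_S(F)\le\Phi_S(F_*)+5|N_S|^2/r.$$

Sum over all clusters of $F_*$. Pairs separated by $F_*$ are counted twice, and everything else once. The left side is at least $\Phi(F)+|C(F)\cap C_*|$. The right side is at most $\Phi(F_*)+w(C_*)+\xi|E|$. ∎

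### 6.2 Merging three ultrametrics

**Lemma 13.** From solutions $F_1,F_2,F_3$ we can compute in polynomial time a solution $G$ with
$$f(G)\le2\sum_{j<l}|C(F_j)\cap C(F_l)|+4\sum_j i(F_j).$$

*Proof.* A *type* is a triple consisting of one cluster from each $F_j$, so every point has a type. A pair of points is an *$s$-pair* if their types differ in exactly $s$ coordinates. Let $\nu_2$ be the number of 2-pairs and $\nu_3$ the number of positive 3-pairs.

*Choosing the clusters.* We remove the clusters of $G$ one at a time. For a type $\sigma$, let $Z(\sigma)$ consist of the remaining points whose types differ from $\sigma$ in at most one coordinate. Among pairs of remaining points, let

* $\alpha(\sigma)$ count the 1-pairs with exactly one end in $Z(\sigma)$;
* $\beta(\sigma)$ count the 2-pairs with at least one end in $Z(\sigma)$.

We claim that some type $\sigma$ of a remaining point has $\alpha(\sigma)\le\beta(\sigma)$. The proof is by averaging, as in deterministic pivoting [vZW].

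A *square* is a set of four types obtained by fixing one coordinate and allowing two values in each of the other two. The types of any 2-pair form a diagonal of exactly one square. Let $m_1,\dots,m_4\ge 0$ be the numbers of remaining points at the corners of a square, in cyclic order.

If $\sigma$ is the first corner, the square contributes $m_3(m_2+m_4)$ to $\alpha(\sigma)$ and $m_1m_3+m_2m_4$ to $\beta(\sigma)$. These contributions account for all of $\alpha(\sigma)$. Indeed, the outside end of a counted 1-pair differs from $\sigma$ in exactly two coordinates, and its inside end lies at one of the two intermediate corners. No pair is counted twice in $\beta(\sigma)$.

Let $m(\sigma)$ be the number of remaining points of type $\sigma$. Adding the four corners of each square gives
$$\sum_\sigma m(\sigma)^2\bigl(\alpha(\sigma)-\beta(\sigma)\bigr)\le\sum_{\text{squares}}(m_1m_3+m_2m_4)\Bigl[(m_1+m_3)(m_2+m_4)-\sum_{j=1}^4m_j^2\Bigr].$$
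Each bracket is nonpositive, by $xy\le(x^2+y^2)/2$. This proves the claim.

Choose such a type, remove $Z=Z(\sigma)$ as a cluster, and repeat. Each 2-pair is counted by $\beta$ in only one round. Hence $G$ separates at most $\nu_2$ of the 1-pairs. It separates no 0-pair.

*Distances inside a cluster.* Write $Z=Q\cup X_1\cup X_2\cup X_3$. Here $Q\ne\emptyset$ consists of the points of type $\sigma$, and $X_j$ consists of those differing from $\sigma$ exactly in coordinate $j$. By symmetry, assume that $x=|X_1|$ is the smallest of the three sizes $|X_j|$.

The set $Z\setminus X_1$ lies in one cluster of $F_1$, and $Q\cup X_1$ lies in one cluster of $F_2$. Let $e_1$ and $e_2$ count the errors of $F_1$ and $F_2$ on these respective sets. On $Q$, the two solutions differ on $d\le e_1+e_2$ pairs.

Use $F_1$ on $Z\setminus X_1$. Attach each $v\in X_1$ with the label $(p,F_2(v,p))$, $p\in Q$, that best reproduces its $F_2$-row on $Q$. All distances in $Z$ are below $h$. By Lemma 3, the number of errors in $Z$ is at most
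$$e_1+e_2+x\sqrt{2d}+x^2/2+x(|X_2|+|X_3|).$$
Since $x\sqrt{2d}\le d+x^2/2$ and $x^2\le|X_2||X_3|$, this is at most
$$2(e_1+e_2)+\sum_{j<l}|X_j||X_l|.$$
The last sum is the number of 2-pairs inside $Z$.

*Total.* A point that is a singleton in all three solutions is a singleton in $G$. Every other point $v$ pays $a_v$ in some $F_j$. So the fees of $G$ are at most the combined fees of the three solutions.

The errors between clusters of $G$ consist of at most $\nu_2$ 1-pairs, some of the separated 2-pairs, and the positive 3-pairs. Adding the errors inside clusters and the fees,
$$f(G)\le2\nu_2+\nu_3+2\sum_j i(F_j).$$
A positive 2-pair or 3-pair belongs to some $C(F_j)\cap C(F_l)$. A negative 2-pair is an error inside a cluster of some $F_j$. Thus $\nu_2+\nu_3\le\sum_{j<l}|C(F_j)\cap C(F_l)|+\sum_ji(F_j)$, and the lemma follows. ∎

### 6.3 Proof of Proposition 10

Fix an integer $\tau\ge3$ and put $C_{-1}=C_0=\emptyset$. For $t=1,\dots,\tau$, obtain $F_t$ from Lemma 12 with weights
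$$w_t(e)=1+\tfrac13\mathbf 1[e\in C_{t-1}]+\tfrac16\mathbf 1[e\in C_{t-2}],$$
and set $C_t=C(F_t)$. For $t\ge3$, merge $F_{t-2},F_{t-1},F_t$ into $G_t$ by Lemma 13. Return the solution $F$ with the smallest $f$ among all $F_t$ and $G_t$.

Put $y_t=|C_t\cap C_*|$ and
$$s_t=i(F_t)+\tfrac13|C_t\cap C_{t-1}|+\tfrac16|C_t\cap C_{t-2}|.$$
Lemma 12 states that
$$f(F_t)+s_t+y_t\le2f(F_*)+\tfrac23y_{t-1}+\tfrac13y_{t-2}+\xi|E|.$$
When we sum over $t$, the $y$-terms on the left dominate those on the right. Also, Lemma 13 gives
$$\sum_{t=3}^\tau f(G_t)\le\sum_{t=1}^\tau\bigl(4|C_t\cap C_{t-1}|+2|C_t\cap C_{t-2}|+12\,i(F_t)\bigr)=12\sum_{t=1}^\tau s_t.$$
Consequently
$$\Bigl(\tau+\frac{\tau-2}{12}\Bigr)f(F)\le\sum_{t=1}^\tau\bigl(f(F_t)+s_t\bigr)\le\tau\bigl(2f(F_*)+\xi|E|\bigr).$$
By Lemma 11,
$$f(F)\le\frac{12\tau}{13\tau-2}\bigl(2f_{\min}+(4/\kappa+\xi)|E|\bigr).$$
Take $\tau$ and $\kappa$ large and $\xi$ small. ∎

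## 7. Rigid ultrametric tasks

Use Section 4 with $\rho=24/13+\delta<2$. Consider a rigid task with reference $U_0$ and optimum $U^*$. Write $\deg=\deg_{U_0}$ and $h=\max U_0$.

The maximum distance of an ultrametric on $n\ge2$ points occurs at least $n/2$ times in some row. If the maximum is positive, take a point in a smallest top-level cluster. By Lemma 7, $\max U^*$ is therefore also a value of $U_0$. Thus $\max U^*\le h$. If $h=0$, then $U_0$ is optimal, so assume $h>0$.

Blank all entries of $D$ exceeding $h$. This leaves the errors of $U_0$ and $U^*$ unchanged and lowers the cost of no solution. So $U^*$ remains optimal, and it suffices to solve the modified task. Truncating distances at $h$ now creates no new errors. We define clusters, positive pairs and negative pairs relative to $h$, as in Section 6.

### 7.1 Cores

Call the clusters of $U_0$ *blocks*. There are at least two. A block $B$ is *clean* if $\sum_{v\in B}\deg(v)\le\eta|B|^2$. The *core* of a clean block is
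$$K_B=\{v\in B:\deg(v)\le|B|/4\},$$
and it satisfies $|B\setminus K_B|\le4\eta|B|$. Let $L$ be the set of points in no core. For a clean block $B$, let
$$X_B=\{v\in L: v\text{ forms more than }|B|/4\text{ positive pairs with }K_B\}.$$

**Lemma 14.** For every clean block $B$, the optimum $U^*$ has at most $\eta|B|^2$ errors meeting $B$, and it has a cluster $S_B$ with $K_B\subseteq S_B\subseteq K_B\cup X_B$.

*Proof.* By (U2), we may replace all distances of $U^*$ on pairs meeting $B$ by those of $U_0$. Optimality gives the first claim.

It follows that $U_0$ and $U^*$ differ on at most $2\eta|B|^2$ pairs meeting $B$. Some $u\in B$ lies in at most $4\eta|B|$ of these pairs. Its $U^*$-cluster $S=S_B$ satisfies $|S\triangle B|\le4\eta|B|$.

Suppose that $v\in K_B\setminus S$. The two rows of $v$ differ throughout $S\cap B$, so
$$\deg_{U^*}(v)\ge|S\cap B|-\deg(v)\ge(3/4-4\eta)|B|.$$
Delete $v$ from $U^*$. Reattach it with the label that Lemma 3 gives for $P=S\cap B$, $M=U_0$ and $M'=U^*$. The new row differs from $U_0(v,\cdot)$ in at most $2\sqrt\eta\,|B|$ entries of $S\cap B$. Outside $S\cup B$, both rows equal $h$. So the new row has at most $(1/4+2\sqrt\eta+4\eta)|B|$ errors, contradicting optimality. Thus $K_B\subseteq S$.

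The block $B$ contains a strict majority of $S_B$, so distinct clean blocks have distinct clusters $S_B$. Hence $S\setminus K_B\subseteq L$.

Let $v\in S\setminus K_B$ form $p$ positive pairs with $K_B$. Isolating $v$ cannot improve $U^*$, so $v$ has at least as many positive as negative pairs in $S$. This gives $p+|S\setminus K_B|\ge|K_B|-p$. Since $|S\setminus K_B|\le8\eta|B|$, we get $p\ge(1-12\eta)|B|/2>|B|/4$. Thus $v\in X_B$. ∎

### 7.2 The algorithm

1. For each clean block $B$, recursively find a good solution $U_B$ for the task restricted to $K_B$. Truncate it at $h$.
2. For $v\in L$, let $a_v$ be the number of errors between $v$ and core points when $v$ is at distance $h$ from all cores. Also consider attaching $v$ to one $U_B$ with $v\in X_B$, using a label in $K_B\times\Lambda$, while keeping it at distance $h$ from the other cores. Let $b_v$ be the minimum of $a_v$ and the numbers of errors between $v$ and core points under these attachments.
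3. Apply Proposition 10 on $L$ with these fees and $\gamma=\eta^2$, obtaining $F$.
4. Remove from $F$ every singleton $v$ with $b_v<a_v$, and attach it to a core so as to attain $b_v$. Place the enlarged cores and the rest of $F$ at mutual distance $h$.

The result $U$ is an ultrametric by (U2) and (U3).

### 7.3 Analysis

Call a pair *outer* if it is not contained in a single core. Let $k'$ and $k^*$ count the outer errors of $U_0$ and $U^*$, respectively. Below, sums over $B$ range over clean blocks. Since $U^*|_{K_B}$ is feasible for the task on $K_B$, the recursive guarantees give
$$\sum_B\operatorname{cost}(U_B)\le\rho(\operatorname{opt}-k^*)+\delta(k-k').\tag{3}$$
It remains to show that $U$ has at most $\rho k^*+\delta k'$ outer errors. All losses will be charged to $k'$, so they do not accumulate with the depth of the recursion.

**The sets $X_B$ are small.** Let $k_B$ count the incidences between points of $B$ and outer errors of $U_0$. Then $k_B\le\eta|B|^2$ and $\sum_Bk_B\le2k'$.

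A point $v\in X_B\cap B$ has $\deg(v)>|B|/4$, and all its errors are outer. A point $v\in X_B\setminus B$ forms more than $|B|/4$ outer errors with $K_B$; count these at their ends in $K_B$. All these incidences are distinct, so $|X_B||B|\le4k_B$. In particular $|X_B|\le4\eta|B|$, and
$$\sum_B|X_B||B|\le8k',\qquad\sum_B\binom{|X_B|}2\le16\eta k'.\tag{4}$$

**The set $E$ of positive pairs in $L$ is small.** Positive pairs between different blocks are outer errors of $U_0$, so there are at most $k'$ of them. A block $B$ that is not clean contains at most $\frac1{2\eta}\sum_{v\in B}\deg(v)$ pairs. For a clean block, $B\setminus K_B$ contains at most $2\sum_{v\in B\setminus K_B}\deg(v)$ pairs. Since $\sum_{v\in L}\deg(v)\le2k'$,
$$|E|\le k'+k'/\eta\le2k'/\eta.\tag{5}$$

**The fee instance has a cheap solution.** Let $z$ count the positive pairs between different cores. These are exactly the errors between different cores, both for $U$ and, by Lemma 14, for $U^*$.

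Take $U^*|_L$ and isolate all points of the sets $S_B\setminus K_B\subseteq X_B$. By (4), this changes at most $16\eta k'$ distances. We now bound the fees of this solution.

If $v\in L$ lies in no $S_B$, then $U^*$ has exactly $a_v$ errors between $v$ and core points. This is at least the fee of $v$.

If $v\in S_B\setminus K_B$, its fee is $b_v$. Both $U_B$ and $U^*|_{K_B}$ have cost at most $\eta|B|^2$, the former because it is good and the latter by Lemma 14. So they differ on at most $2\eta|B|^2$ pairs. By Lemma 3, $b_v$ exceeds the number of $U^*$-errors between $v$ and core points by at most $2\sqrt\eta\,|B|$.

Summing and using (4),
$$z+f_{\min}\le k^*+16\eta k'+16\sqrt\eta\,k'\le k^*+32\sqrt\eta\,k'.\tag{6}$$

**The cost of the output.** In $U$, the number of errors between $v\in L$ and core points equals the fee of $v$ in $F$. Distances within $L$ agree with $F$, except possibly between points attached to the same core. By (4), (5), (6) and Proposition 10, the number of outer errors of $U$ is at most
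$$
\begin{aligned}
z+f(F)+16\eta k'
&\le\rho(z+f_{\min})+\eta^2|E|+16\eta k'\\
&\le\rho k^*+(64\sqrt\eta+18\eta)k'\\
&\le\rho k^*+\delta k'.
\end{aligned}
$$
Together with (3), this gives $\operatorname{cost}(U)\le\rho\operatorname{opt}+\delta k$. The cheaper of $U$ and $U_0$ is therefore good.

**Proof of Theorem 1.** By induction on $n$, Section 4 and the algorithm above find a good solution for every ultrametric task. Each call recurses on disjoint nonempty proper subsets of its points. There are thus $O(n)$ calls, each taking polynomial time. Every distance produced is zero or an input entry.

Iterating as in Section 4 gives the ratio $(24/13+\delta)/(1-\delta)$, which tends to $24/13$ as $\delta\to0$. Theorem 2 transfers the result to tree metrics. All steps are deterministic. ∎

## References

* **[ABFPT]** R. Agarwala, V. Bafna, M. Farach, M. Paterson, M. Thorup. On the approximability of numerical taxonomy (fitting distances by tree metrics). *SIAM J. Comput.* 28(3), 1999.
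* **[AKK]** S. Arora, D. Karger, M. Karpinski. Polynomial time approximation schemes for dense instances of NP-hard problems. *J. Comput. Syst. Sci.* 58(1), 1999.
* **[AKLL]** H.-C. An, M.-J. Kao, C. Lee, M.-T. Lee. Handling LP-rounding for hierarchical clustering and fitting distances by ultrametrics. arXiv:2504.06700, 2025.
* **[BDMN]** S. Bhore, D. Dey, A. de Mesmay, A. Newman. Fitting Euclidean distances with minimum disagreements. arXiv:2612.07493, 2026.
* **[CDKPT]** V. Cohen-Addad, D. Das, E. Kipouridis, N. Parotsidis, M. Thorup. Fitting distances by tree metrics minimizing the total error within a constant factor. FOCS 2021. arXiv:2110.02807.
* **[CFG+]** V. Cohen-Addad, C. Fan, S. Ghoshal, E. Lee, A. de Mesmay, A. Newman, T. C. Wang. A PTAS for $\ell_0$-low rank approximation: solving dense CSPs over reals. SODA 2024.
* **[CFLM]** V. Cohen-Addad, C. Fan, E. Lee, A. de Mesmay. Fitting metrics and ultrametrics with minimum disagreements. FOCS 2022. arXiv:2208.13920.
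* **[CG]** M. Charikar, R. Gao. Improved approximations for ultrametric violation distance. SODA 2024. arXiv:2311.04533.
* **[CLLN]** V. Cohen-Addad, E. Lee, S. Li, A. Newman. Handling correlated rounding error via preclustering: a 1.73-approximation for correlation clustering. FOCS 2023.
* **[CLP+]** V. Cohen-Addad, D. R. Lolck, M. Pilipczuk, M. Thorup, S. Yan, H. Zhang. Combinatorial correlation clustering. STOC 2024. arXiv:2404.05433.
* **[GGR]** O. Goldreich, S. Goldwasser, D. Ron. Property testing and its connection to learning and approximation. *J. ACM* 45(4), 1998.
* **[Kip]** E. Kipouridis. Fitting tree metrics with minimum disagreements. ESA 2023. arXiv:2307.16066.
* **[KS]** M. Karpinski, W. Schudy. Linear time approximation schemes for the Gale–Berlekamp game and related minimization problems. STOC 2009.
* **[vZW]** A. van Zuylen, D. P. Williamson. Deterministic pivoting algorithms for constrained ranking and clustering problems. *Math. Oper. Res.* 34(3), 2009.
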